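\documentclass[12pt]{amsart}
\usepackage{amssymb,a4wide}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\hH}{\mathcal H}
\newcommand{\lk}{{\rm lk}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Vertex links and the Singer conjecture]{Vertex links and the Singer conjecture for cubical manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The short cubical $h$-polynomial of a cubical complex is the sum of the $h$-polynomials of its vertex links. An $\ell^2$-counterpart of this formula is established: each $\ell^2$-Betti number of a compact nonpositively curved cube complex is at most the sum of the corresponding numbers for the right-angled Coxeter groups of its vertex links. Together with a recent theorem of Choi on these groups, this proves the Singer conjecture for all closed nonpositively curved cubical manifolds, in every dimension and with no hypothesis on the fundamental group. The conjecture is also proved for manifolds with a Haken hierarchy.
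\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

The Singer conjecture asserts that the $\ell^2$-Betti numbers of the universal cover of a closed aspherical $d$-manifold vanish outside degree $d/2$; see \cite[Chapter 11]{Lu02}. Nonpositively curved cubical manifolds form a basic test class. Charney and Davis \cite{CD95} studied their Euler characteristics by writing them as sums of contributions from the vertex links. Davis and Okun \cite{DO01} proved the Singer conjecture in dimension at most four for those which arise from right-angled Coxeter groups.

In dimension at most four the conjecture was proved for manifolds with hierarchies by Okun and Schreve \cite{OS16}, and a proof for all aspherical $4$-manifolds is announced in \cite{OAI26}. The closest earlier result in higher dimensions is due to Choi \cite{Ch26}. He proved the conjecture whenever a finite index subgroup of the fundamental group embeds in a right-angled Artin group. This covers the right-angled Coxeter groups, but it forces the fundamental group to be residually finite. For $d \ge 4$, that of a nonpositively curved cubical $d$-manifold need not be so (Example \ref{ex:nonrf}).

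Our approach shares its vertex-by-vertex viewpoint with Athanasiadis' theory of cubical local $h$-vectors \cite{Ath12}. There a cubical invariant is split into one term for each vertex, starting from Hetyei's formula (\ref{eq:hetyei}), and a simplicial argument is applied to each term \cite[Section 5]{Ath12}. Division by $1+x$ leads from the short form of the invariant to a finer long form \cite[Section 6]{Ath12}. We carry out this splitting for $\ell^2$-cochain complexes instead of face numbers, and show that the resulting long polynomial has nonnegative coefficients (Theorem \ref{thm:nonn}). In particular, for every finite nonpositively curved cube complex $K$ and every $i$,
\begin{equation} \label{eq:intro}
  b_i^{(2)} (\widetilde K) \ \le \ \sum_{v} \, b_i^{(2)} (W_{\lk(v)}),
\end{equation}
where $v$ ranges over the vertices of $K$ and $W_L$ is the right-angled Coxeter group of $L$. This inequality does not depend on \cite{Ch26}. Applying Choi's theorem to its right-hand side, we obtain the Singer conjecture for every closed nonpositively curved cubical manifold (Corollary \ref{cor:singer}). The same method proves the conjecture, in all dimensions, for PL manifolds with a hierarchy of the Haken type considered in \cite{DE14, FR11} (Corollary \ref{cor:haken}).

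The cochain complex does not split over the vertices as it stands, so we deform it to one which does. The deformation is in the spirit of Witten \cite{Wi82} and of the Morse functions obtained by orienting hyperplanes \cite{BB97, JNW21}. Here the two orientations of a hyperplane are replaced by complementary projections, which commute when hyperplanes cross. The invariance of $\ell^2$-dimension under unitary twisting, used in Lemma \ref{lem:circle}, is a form of Fell's absorption principle; compare \cite{Lu18}.

Section \ref{sec:back} collects background. The short and long $\ell^2$-polynomials are introduced in Section \ref{sec:short}. The main results are stated in Section \ref{sec:main}, and the nonnegativity theorem on which they rest is proved in Section \ref{sec:nonn}. Hierarchies are treated in Section \ref{sec:gen}.

\section{Cube complexes and $\ell^2$-Betti numbers}
\label{sec:back}

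This section fixes notation and records the results we use. Our general references are \cite{Da08, DO01, Lu02}. Inequalities between polynomials are coefficientwise.

\subsection{Cube complexes}
A cube complex is \emph{nonpositively curved} if the link $\lk(v)$ of each vertex is a flag simplicial complex. It is ${\rm CAT}(0)$ if, in addition, it is simply connected. In a ${\rm CAT}(0)$ cube complex the following hold \cite{Sa95, HW08}.
\begin{itemize}
\item[(H1)] Every hyperplane separates the complex into two sides, and distinct edges at a vertex are dual to distinct hyperplanes.
\item[(H2)] The hyperplanes dual to two edges at a vertex cross if and only if these edges span a square.
\end{itemize}
The short cubical $h$-polynomial \cite{Ad96} of a finite $d$-dimensional cube complex $K$ is $h^{(sc)}(K,x) = \sum_F (2x)^{\dim F} (1-x)^{d - \dim F}$, where $F$ ranges over the cubes of $K$. If $K$ is pure, Hetyei's formula \cite[Theorem 9]{Ad96} states that
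\begin{equation} \label{eq:hetyei}
  h^{(sc)} (K,x) \ = \ \sum_v \, h(\lk(v), x).
\end{equation}

\subsection{$\ell^2$-Betti numbers}
A \emph{$G$-complex} will mean a CW-complex $X$ on which a countable group $G$ acts by permuting cells, with finite cell stabilizers and finitely many orbits of cells. Let $C^i(X)$ be the Hilbert space of square summable complex $i$-cochains, with an orthonormal basis of oriented cells, and let $\delta^i$ be the coboundary map. A closed invariant subspace $V \subseteq C^i(X)$, with orthogonal projection $P$, has von Neumann dimension
\begin{equation} \label{eq:dim}
  \dim_G V \ = \ \sum_c \, \frac{1}{|G_c|} \, \langle Pc, c \rangle,
\end{equation}
where $c$ ranges over representatives of the orbits of $i$-cells. We use three standard properties \cite[Section 1.1]{Lu02}.
\begin{itemize}
\item[(D1)] A bounded equivariant map $T$ between Hilbert $G$-modules, with domain $V$, satisfies $\dim_G V = \dim_G \ker T + \dim_G \overline{{\rm im}\, T}$.
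\item[(D2)] Dimension is preserved by induction from a subgroup.
\item[(D3)] Restriction to a subgroup of finite index multiplies dimension by the index.
\end{itemize}
Set $c_i(X) = \dim_G C^i(X)$ and $k_i(X) = \dim_G \ker \delta^i$. By (D1), the $\ell^2$-Betti numbers of $X$ are
\begin{equation} \label{eq:betti}
  b_i^{(2)} (X;G) \ = \ k_i(X) + k_{i-1}(X) - c_{i-1}(X).
\end{equation}
They are invariant under subdivision and equivariant homotopy equivalence. We write $B(X,x) = \sum_i b_i^{(2)}(X;G) \, x^i$, suppressing $G$ from the notation.

\subsection{Right-angled Coxeter groups}
Let $L$ be a finite flag complex. The group $W_L$ has one generator $s$ for each vertex of $L$, subject to $s^2 = 1$ and to the commutation of adjacent generators. Its Davis complex $\Sigma_L$ is a ${\rm CAT}(0)$ cube complex, with one $|\sigma|$-cube for each coset $wW_\sigma$, where $\sigma \in L$. By definition, $b_i^{(2)}(W_L) = b_i^{(2)}(\Sigma_L; W_L)$.

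Define commuting or noncommuting projections on $\ell^2(W_L)$, according as the generators commute or not, by
\begin{equation} \label{eq:proj}
  (p_s^{\pm} f)(w) \ = \ \tfrac12 \big( f(w) \pm f(ws) \big).
\end{equation}
A cochain on the cubes of type $\sigma$ is a function on $W_L$ which changes sign under right multiplication by each $s \in \sigma$. Thus
\begin{equation} \label{eq:davis}
  C^i (\Sigma_L) \ \cong \ \bigoplus_{\sigma \in L, \ |\sigma| = i} \ \Big( \prod_{s \in \sigma} p_s^- \Big) \, \ell^2(W_L).
\end{equation}
Up to a nonzero scalar, the component of $\delta$ from $\sigma$ to $\sigma \cup \{s\}$ is $p_s^-$ times the simplicial incidence sign. Each summand has dimension $2^{-i}$.

A complex $L$ of dimension $d-1$ is an \emph{$\FF_2$-homology sphere} if the link of every face $\sigma$, including the empty face, has the $\FF_2$-homology of a sphere of dimension $d-1-|\sigma|$. The following is \cite[Theorem 1.1]{Ch26}, applied to the quotient of $\Sigma_L$ by the commutator subgroup of $W_L$. Its hypotheses are verified for this space in \cite[Section 2 and Lemma 4.6]{Ch26}.

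\begin{theorem}[Choi] \label{thm:choi}
If $L$ is a flag $\FF_2$-homology sphere of dimension $d-1$, then $b_i^{(2)}(W_L) = 0$ for $i \ne d/2$.
\end{theorem}

\section{The short and long $\ell^2$-polynomials}
\label{sec:short}

In this section and the next two, $X$ is a ${\rm CAT}(0)$ cube complex on which $G$ acts properly and cocompactly by cubical automorphisms. We abbreviate $W_{\lk(v)}$ and $\Sigma_{\lk(v)}$ to $W_v$ and $\Sigma_v$. The symbol $\sum_{[v]}$ denotes a sum over representatives of the orbits of vertices.

Every $i$-cube has $2^i$ vertices, so (\ref{eq:davis}) gives
\begin{equation} \label{eq:count}
  \sum_{[v]} \, \frac{c_i(\Sigma_v)}{|G_v|} \ = \ c_i(X).
\end{equation}

\begin{definition} \label{def:short}
The \emph{short} and \emph{long $\ell^2$-polynomials} of $X$ are defined by
$$ S(X,x) \ = \ \sum_{[v]} \, \frac{B(\Sigma_v, x)}{|G_v|}, \qquad (1+x) \, Q(X,x) \ = \ S(X,x) - B(X,x). $$
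\end{definition}

By (\ref{eq:betti}) and (\ref{eq:count}), $Q(X,x)$ is indeed a polynomial, namely
\begin{equation} \label{eq:long}
  Q(X,x) \ = \ \sum_i \Big( \sum_{[v]} \frac{k_i(\Sigma_v)}{|G_v|} \, - \, k_i(X) \Big) \, x^i.
\end{equation}

\begin{example} \label{ex:short}
(a) For $X = \Sigma_L$ and $G = W_L$ there is one free orbit of vertices, with link $L$. Hence $Q(X,x) = 0$.

(b) Let $X$ be the tree with three edges at a common vertex, and let $G$ be trivial. Each leaf contributes $1/2$ to $S(X,x)$ and the center contributes $x/2$. Since $B(X,x) = 1$, we get $Q(X,x) = 1/2$. \qed
\end{example}

Under cubical barycentric subdivision, a face $F$ contributes $(1+x)^{\dim F} h(\lk(F),x)$ to the short cubical $h$-polynomial \cite[Example 4.9]{Ath12}. In the $\ell^2$-setting, the faces of positive dimension contribute nothing.

\begin{proposition} \label{prop:sd}
The polynomials $S$ and $Q$ are unchanged by cubical barycentric subdivision.
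\end{proposition}

\begin{proof}
The original vertices keep their links and stabilizers. The link of a new vertex is a suspension, so its Coxeter group has an infinite dihedral direct factor. All $\ell^2$-Betti numbers of such a group vanish, by the K\"unneth formula. Thus $S$ is unchanged, and so is $B$.
\end{proof}

\section{Main results}
\label{sec:main}

The following theorem is proved in Section \ref{sec:nonn}. We first discuss its consequences.

\begin{theorem} \label{thm:nonn}
If $G$ acts properly and cocompactly on a ${\rm CAT}(0)$ cube complex $X$, then $Q(X,x) \ge 0$. In particular,
$$ b_i^{(2)} (X;G) \ \le \ \sum_{[v]} \, \frac{b_i^{(2)}(W_v)}{|G_v|} \qquad \text{for every } i. $$
\end{theorem}

Inequality (\ref{eq:intro}) is the case of a free action.

\begin{corollary} \label{cor:singer}
Let $K$ be a finite connected nonpositively curved cube complex which is a closed $d$-manifold or, more generally, whose vertex links are $\FF_2$-homology spheres of dimension $d-1$. Then
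$$ b_i^{(2)} (\widetilde K) \ = \ \begin{cases}
 (-1)^{d/2} \, 2^{-d} \, h^{(sc)}(K,-1), & \text{if } i = d/2, \\
 0, & \text{otherwise.} \end{cases} $$
\end{corollary}

\begin{proof}
The vertex links of a cubulated manifold are integral, and hence $\FF_2$-, homology spheres. By Theorem \ref{thm:choi}, the right-hand side of (\ref{eq:intro}) vanishes for $i \ne d/2$. The remaining value is determined by $B(\widetilde K, -1) = \chi(K) = 2^{-d} h^{(sc)}(K,-1)$.
\end{proof}

The same vanishing holds, with the same proof, for every proper cocompact action on a ${\rm CAT}(0)$ cube complex with such links. The next example, a cubical version of the reflection group trick \cite[Chapter 11]{Da08}, shows that Corollary \ref{cor:singer} covers manifolds to which \cite{Ch26} does not apply.

\begin{example} \label{ex:nonrf}
For $d \ge 4$ we construct a closed nonpositively curved cubical $d$-manifold whose fundamental group is not residually finite. We use the following fact twice: a flag triangulation $N$ of a codimension zero PL submanifold of a sphere is a full subcomplex of a flag triangulation of that sphere. To see this, extend the triangulation and perform stellar subdivisions on all simplices outside $N$, in order of decreasing dimension.

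Let $Y$ be a finite square complex, covered by a product of two trees, whose fundamental group is not residually finite \cite{BM00}. After subdividing, we may assume that its closed cells are embedded and that any two of them meet in a face or not at all. Its vertex links are complete bipartite graphs. Orient its edges and squares.

For each square $f$, choose an oriented flag PL $(d-3)$-sphere $T_f$. For each edge $e$, choose an oriented flag PL $(d-2)$-sphere $S_e$ which contains, as a full subcomplex, the disjoint union of the cones $f * T_f$ over the squares $f \supset e$. We embed these cones so that the orientations of $f \times {\rm cone}(T_f)$ and $e \times {\rm cone}(S_e)$ agree. All vertices introduced at any step are new.

For a vertex $v$, let $N_v$ be the union of the cones $e * S_e$ over the edges $e \ni v$, where the apex $f \in S_e$ is identified with the other edge of $f$ at $v$. Cutting at the midpoints of the edges of $\lk(v)$ displays $N_v$ as a union of $(d-1)$-balls glued along disjoint boundary discs. By our choice of orientations it is an orientable handlebody, so it embeds in the $(d-1)$-sphere. Since $\lk(v)$ has no triangles, each $e * S_e$ is full in $N_v$, and every clique of $N_v$ lies in one of these cones. Thus $N_v$ is flag, and it is a full subcomplex of a flag PL $(d-1)$-sphere $S_v$.

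Let $I$ be the set of all vertices introduced, excluding the apices $e$ and $f$. Let $T_e$ and $T_v$ be the full subcomplexes of $S_e$ and $S_v$ on their vertices in $I$. Write $Z(T)$ for the union of the faces of $[-1,1]^I$ whose sets of free coordinates belong to $T$, and put
$$ K \ = \ \bigcup_F \, F \times Z(T_F) \ \subseteq \ Y \times [-1,1]^I, $$
where $F$ ranges over the cells of $Y$. Every vertex of $K$ over $v$ has link $S_v$. Hence $K$ is a closed nonpositively curved cubical $d$-manifold. It retracts onto $Y \times \{(1,\dots,1)\}$, so the fundamental group of one of its components contains $\pi_1(Y)$. \qed
\end{example}

Corollary \ref{cor:singer} requires the cube complex itself to be a homology manifold, and our method leaves the following open.

\begin{question}
Does the Singer conjecture hold for every closed aspherical manifold whose fundamental group acts properly and cocompactly on some ${\rm CAT}(0)$ cube complex?
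\end{question}

\section{Nonnegativity of the long $\ell^2$-polynomial}
\label{sec:nonn}

This section proves Theorem \ref{thm:nonn}. We construct a pencil of operators $\delta_z$ which is unitarily equivalent to a multiple of the coboundary map of $X$ for $|z| = 1$, and which splits over the vertices for $z=0$. The following lemma allows us to compare the two.

\begin{lemma} \label{lem:pencil}
Let $A_0, A_1 : V \to V'$ be bounded equivariant maps between Hilbert $\Gamma$-modules of finite dimension. If $\dim_\Gamma \ker (A_0 + zA_1) \ge \kappa$ for infinitely many $z \in \CC$, then $\dim_\Gamma \ker A_0 \ge \kappa$.
\end{lemma}

\begin{proof}
Fix $n \ge 1$. Let $E \subseteq V^n$ be the closed submodule of polynomials $f(z) = \sum_{j<n} f_j z^j$, with coefficients in $V$, for which $(A_0 + zA_1) f(z)$ is the zero polynomial.

Choose distinct numbers $z_0,\dots,z_n$ as in the hypothesis. By Lagrange interpolation, evaluation at these points identifies $V^n$ with the kernel of a bounded equivariant map $\lambda: V^{n+1} \to V$. The polynomial $(A_0 + zA_1) f(z)$ has degree at most $n$, so it is zero exactly when it vanishes at all the $z_j$. Thus $E$ is isomorphic to the kernel of the restriction of $\lambda$ to $\bigoplus_j \ker (A_0 + z_j A_1)$, and (D1) gives
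$$ \dim_\Gamma E \ \ge \ (n+1) \, \kappa - \dim_\Gamma V. $$

For $0 \le j \le n$, let $E_j$ consist of those $f \in E$ with $f_0 = \cdots = f_{j-1} = 0$. For $j<n$, the map $f \mapsto f_j$ sends $E_j$ into $\ker A_0$ and has kernel $E_{j+1}$. Hence $\dim_\Gamma E \le n \dim_\Gamma \ker A_0$. The result follows by dividing by $n$ and letting $n \to \infty$.
\end{proof}

In view of Proposition \ref{prop:sd}, we may replace $X$ by its cubical barycentric subdivision. Each edge then joins the barycenter of a face to that of a larger face, and we orient it in this direction. Opposite edges of a square are oriented alike. Therefore we may assume that the two sides of every hyperplane are labelled $+$ and $-$ in a $G$-invariant way. If a hyperplane $H$ does not cross a cube $F$, we write $\eps(H,F)$ for the side on which $F$ lies.

Let $W$ be the right-angled Coxeter group with one generator $s_H$ for each hyperplane $H$ of $X$, where two generators commute when their hyperplanes cross. By (H1) and (H2), the generators for the hyperplanes dual to the edges at a vertex $v$ generate a copy of $W_v$. The group $G$ permutes the generators of $W$, and we set $\Gamma = W \rtimes G$.

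Regard $W$ as a discrete space. The formula $(u,g)(y,w) = (gy, u \, g(w))$ makes $X \times W$ a $\Gamma$-complex. Its orbits of cells are represented by the cells $F \times \{1\}$, with stabilizers $G_F$, where $F$ runs through the $G$-orbits of cubes. Its cochain spaces are
$$ D^i \ = \ C^i(X) \otimes \hH, \qquad \hH \ = \ \ell^2(W). $$
Let $p_H^{\pm}$ be the projections on $\hH$ given by (\ref{eq:proj}) with $s = s_H$. For $z \in \CC$ and $\eps = \pm$, put
$$ a_H^{\eps} \ = \ p_H^{\eps} + z \, p_H^{-\eps}. $$
If $F'$ is a facet of a cube $F$, exactly one hyperplane $H$ crosses $F$ but not $F'$. We define $\delta_z^i : D^i \to D^{i+1}$ as the operator whose block from $F' \otimes \hH$ to $F \otimes \hH$ is
\begin{equation} \label{eq:pencil}
  [F:F'] \ a_H^{\eps(H,F')},
\end{equation}
where $[F:F']$ is the incidence number. All other blocks are zero. This operator is bounded and is a polynomial of degree at most one in $z$. It is $\Gamma$-equivariant, because the action of $(u,g)$ on $\hH$ conjugates $p_H^\eps$ to $p_{gH}^\eps$, and $G$ preserves the labels of the sides.

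\begin{lemma} \label{lem:circle}
If $|z| = 1$, then $\dim_\Gamma \ker \delta_z^i = k_i(X)$.
\end{lemma}

\begin{proof}
The operators $a_H^\eps$ are now unitary. For cubes $E \subseteq F$, let $a(F,E)$ be the product of the $a_H^{\eps(H,E)}$ over all hyperplanes $H$ which cross $F$ but not $E$. Hyperplanes which cross $F$ cross each other, so these factors commute, and
$$ a(F,E') \, a(E',E) \ = \ a(F,E) \qquad \text{for } E \subseteq E' \subseteq F. $$
Thus the $a(F,E)$ define a flat unitary connection on the order complex of the face poset of $X$. Since this complex is simply connected, there are unitary operators $U_F$ on $\hH$ with $U_F \, a(F,E) = U_E$ for all $E \subseteq F$.

The block diagonal operator $U = \bigoplus_F U_F$ satisfies $U \delta_z^i \, U^{-1} = \delta^i \otimes 1$. Hence, if $P$ is the projection onto $\ker \delta^i$, the projection onto $\ker \delta_z^i$ is $U^{-1} (P \otimes 1) U$. Although $U$ need not be equivariant, for every unit vector $\xi \in \hH$ we have
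$$ \big\langle U^{-1} (P \otimes 1) U (F \otimes \xi), \, F \otimes \xi \big\rangle \ = \ \langle PF, F \rangle \, \| U_F \xi \|^2 \ = \ \langle PF, F \rangle. $$
Take $\xi$ to be the indicator function of $1 \in W$ and apply (\ref{eq:dim}).
\end{proof}

\begin{lemma} \label{lem:zero}
We have $\dim_\Gamma \ker \delta_0^i = \sum_{[v]} k_i(\Sigma_v) / |G_v|$.
\end{lemma}

\begin{proof}
For a vertex $v$ of a cube $F$, let $p_{v,F}$ be the product of the commuting projections $p_H^{\eps(H,v)}$ over the hyperplanes $H$ which cross $F$. As $v$ runs through the vertices of $F$, every pattern of signs occurs exactly once. Hence the $p_{v,F}$ are mutually orthogonal projections with sum $1$, and
\begin{equation} \label{eq:split}
  D^i \ = \ \bigoplus_v \, D_v^i, \qquad D_v^i \ = \bigoplus_{F \ni v, \ \dim F = i} F \otimes p_{v,F} \hH,
\end{equation}
where $v$ ranges over all vertices of $X$. For $z=0$, the block (\ref{eq:pencil}) is $[F:F'] \, p_H^{\eps(H,F')}$. If $v \in F'$, then $p_H^{\eps(H,F')} p_{v,F'} = p_{v,F}$. Therefore $\delta_0^i$ maps $D_v^i$ into $D_v^{i+1}$.

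On $D_v^\bullet$, the operator $\delta_0$ involves only right multiplication by elements of $W_v$. It thus preserves the subspace $\bar D_v^\bullet$ obtained by replacing $\hH$ with $\ell^2(W_v)$. This subspace is invariant under $\Gamma_v = W_v \rtimes G_v$. Its translates by coset representatives of $\Gamma_v$ in $\Gamma$ are mutually orthogonal and span $\bigoplus_{v' \in Gv} D_{v'}^\bullet$, since they correspond to the pairs consisting of a vertex $v' \in Gv$ and a left coset of $W_{v'}$ in $W$. By (D2) and (D3),
$$ \dim_\Gamma \ker \delta_0^i \ = \ \sum_{[v]} \, \frac{1}{|G_v|} \, \dim_{W_v} \big( \bar D_v^i \cap \ker \delta_0^i \big). $$

Finally, let $\eta$ be the character of $W_v$ with $\eta(s_H) = -\eps(H,v)$. Multiplication by $\eta$ on $\ell^2(W_v)$ conjugates $p_H^{\eps(H,v)}$ to $p_H^-$. It sends invariant subspaces to invariant subspaces and fixes the indicator function of $1$, so it preserves dimensions. The cubes which contain $v$ correspond to the faces of $\lk(v)$, and for suitable orientations their incidence numbers are the simplicial ones. Thus multiplication by $\eta$ carries $(\bar D_v^\bullet, \delta_0)$ to the complex (\ref{eq:davis}) for $L = \lk(v)$, and the kernel in degree $i$ has dimension $k_i(\Sigma_v)$.
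\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nonn}]
Lemmas \ref{lem:pencil} and \ref{lem:circle} give $\dim_\Gamma \ker \delta_0^i \ge k_i(X)$. By Lemma \ref{lem:zero}, this says that the coefficient of $x^i$ in (\ref{eq:long}) is nonnegative. Hence $Q(X,x) \ge 0$, and so $S(X,x) \ge B(X,x)$.
\end{proof}

\section{Generalizations}
\label{sec:gen}

Geometrically, passing to $z=0$ cuts $X$ along its hyperplanes and turns the cuts into mirrors. This section applies the same operation to one hypersurface at a time. We work in the PL category.

\subsection{Cutting along a hypersurface}
We regard a compact manifold with corners $M$ as an orbifold whose facets are mirrors meeting at right angles. We assume that each component is the orbifold quotient of a simply connected manifold $X$ by a proper action of a group $G$, and let $B(M,x)$ be the sum of the polynomials $B(X,x)$ over the components. A closed manifold is the case in which there are no mirrors.

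A \emph{cut} is a compact, properly embedded hypersurface $F \subseteq M$ which has a collar $F \times [0,1]$ compatible with the corner structure, and whose preimage in each $X$ has simply connected components. The last condition says that $F$ is $\pi_1$-injective in the orbifold sense. Let $M|F$ be the result of cutting $M$ open along $F$, with both copies of $F$ as new mirrors.

\begin{theorem} \label{thm:cut}
For every cut $F$, the orbifold $M|F$ satisfies the above assumption, and $B(M|F, x) - B(M,x)$ is the product of $1+x$ with a polynomial with nonnegative coefficients.
\end{theorem}

\begin{proof}
We may assume that $M = X/G$ is connected. Give $M$ a cell structure which is a product on the collar, and lift it to $X$. Denote the lifted collars by $X_e \times [0,1]$ and the components of the complement of their interiors by $X_v$. Since $X$ is simply connected, the indices $e$ and $v$ are the edges and vertices of a tree, and $G$ preserves the orientation of its edges given by the collar. By van Kampen's theorem, each $X_v$ is simply connected.

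Let $W$ be the free product of groups $\langle s_e \rangle$ of order two, one for each edge. Let $W_v$ be generated by the $s_e$ with $e \ni v$, and set $\Gamma = W \rtimes G$ and $\Gamma_v = W_v \rtimes G_v$. Form a manifold $Z_v$ from $W_v \times X_v$ by joining $\{w\} \times X_e$ to $\{ws_e\} \times X_e$ with a copy of $X_e \times [0,1]$, once for each $e \ni v$ and each coset $w \langle s_e \rangle$. This is a tree of simply connected spaces glued along connected subspaces, so it is simply connected. It is a $\Gamma_v$-complex. As $v$ runs through the $G$-orbits of vertices, the quotients $Z_v / \Gamma_v$ are the components of $M|F$. This proves the first assertion.

Define $\hH$, $D^i$, $p_e^\pm$ and $a_e^\pm$ as in Section \ref{sec:nonn}, and let $\eps(e,v)$ be the side of the collar $e$ on which $X_v$ lies. We obtain $\delta_z$ from $\delta \otimes 1$ as follows. For each cell $c$ of $X_e$ and each $v \in e$, multiply by $a_e^{\eps(e,v)}$ the block from the copy of $c$ in $X_v$ to the cell $c \times (0,1)$. Leave all other blocks unchanged. The resulting pencil is bounded and $\Gamma$-equivariant.

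Let $|z| = 1$. Because the indices form a tree, there are unitary operators $U_v$ and $U_e$ on $\hH$ with $U_e \, a_e^{\eps(e,v)} = U_v$ whenever $v \in e$. Using $U_v$ on the cells of $X_v$ and $U_e$ on the cells $c \times (0,1)$, we conjugate $\delta_z$ to $\delta \otimes 1$. The computation in Lemma \ref{lem:circle} gives $\dim_\Gamma \ker \delta_z^i = k_i(X)$.

For $z=0$, the complex $D^\bullet$ is the direct sum of the subcomplexes
$$ D_v^i \ = \ \big( C^i(X_v) \otimes \hH \big) \, \oplus \, \bigoplus_{e \ni v} \, C^{i-1}(X_e) \otimes p_e^{\eps(e,v)} \hH. $$
As in Lemma \ref{lem:zero}, the sum over the orbit of $v$ is induced from the $\Gamma_v$-subcomplex $\bar D_v^\bullet$, in which $\hH$ is replaced by $\ell^2(W_v)$. The character $\eta(s_e) = -\eps(e,v)$ of $W_v$ is $G_v$-invariant. Multiplication by it preserves $\Gamma_v$-dimensions and conjugates $p_e^{\eps(e,v)}$ to $p_e^-$. After rescaling the collar summands by a constant, it identifies $\bar D_v^\bullet$ with $C^\bullet(Z_v)$, since a cochain on the collars of type $e$ changes sign when $w$ is replaced by $ws_e$. By (D2) and Lemma \ref{lem:pencil},
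$$ \sum_{[v]} c_i(Z_v) \ = \ c_i(X), \qquad \sum_{[v]} k_i(Z_v) \ = \ \dim_\Gamma \ker \delta_0^i \ \ge \ k_i(X), $$
where dimensions on $Z_v$ are taken with respect to $\Gamma_v$. The second assertion now follows from (\ref{eq:betti}).
\end{proof}

\subsection{Hierarchies}
A \emph{flag cell} is a compact contractible $d$-manifold with corners such that every nonempty intersection of $j$ distinct facets is a contractible face of codimension $j$, and the nerve of the facets is a flag complex. A closed connected $d$-manifold has a \emph{hierarchy} if a finite sequence of cuts turns it into a disjoint union of flag cells. This definition follows the orbifold treatment by Davis and Edmonds \cite{DE14} of the Haken manifolds of Foozwell and Rubinstein \cite{FR11}.

\begin{corollary} \label{cor:haken}
If a closed $d$-manifold $M$ has a hierarchy, then $b_i^{(2)}(\widetilde M) = 0$ for $i \ne d/2$.
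\end{corollary}

\begin{proof}
Repeated application of Theorem \ref{thm:cut} gives $B(M,x) \le \sum_P B(P,x)$, where $P$ ranges over the flag cells at the end of the hierarchy. Fix such a cell $P$, with nerve $L$. Its orbifold fundamental group is $W_L$. Since all faces of $P$ are contractible, its orbifold universal cover is equivariantly homotopy equivalent to $\Sigma_L$; see \cite[Chapters 8--10]{Da08}. Thus $B(P,x) = B(\Sigma_L, x)$.

For $\sigma \in L$, the corresponding face of $P$ is a compact contractible manifold of dimension $d - |\sigma|$, so its boundary has the homology of a sphere of dimension $d-1-|\sigma|$. This boundary is covered by contractible faces, with nerve the link of $\sigma$ in $L$. By the nerve theorem, $L$ is an $\FF_2$-homology sphere of dimension $d-1$. The result follows from Theorem \ref{thm:choi}.
\end{proof}

\end{document}
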